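\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\mc}{\mathcal}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title[Metropolis walk of hard spheres]{Metropolis walk of hard spheres at positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Metropolis algorithm for hard spheres in a torus of side $L$, with one sphere displaced at a time by at most $h$. At small densities, independent of $L$, we prove a Poincar\'e inequality with the optimal constant $L^2/h^2$, up to a small exceptional set. It follows that from all but a polynomially small fraction of the initial configurations, the walk mixes in $O(L^2h^{-2}\log^2L)$ sweeps. This is sharp up to the logarithms.
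\end{abstract}

\maketitle

\section{Introduction}

This work concerns the random walk introduced in 1953 by Metropolis et al.\ \cite{Met} to simulate hard discs. One of $N$ non-overlapping spheres is displaced by a uniform vector of length at most $h$, and the move is cancelled if it creates an overlap. If $F$ is the set of positions left available by the other spheres, the moving sphere performs the ball walk
\[
K_hu(p)=u(p)+\frac1{|B(p,h)|}\int_{B(p,h)\cap F}\big(u(q)-u(p)\big)\,dq .
\]
Diaconis, Lebeau and Michel \cite{DLM} proved a spectral gap of order $h^2$ for $N$ discs of radius $\epsilon$ in a fixed box, when $N\epsilon$ is small. This forces the density $N\epsilon^2$ to vanish as $N\to\infty$, and their constants depend on $N$ in an unspecified way. Kannan, Mahoney and Montenegro \cite{KMM} proved rapid mixing at positive density when a sphere may jump anywhere in the box, but they could treat local moves only in dimension one; see also \cite{RW}. The range of densities for chains with global moves, or with creation and deletion of spheres, has since been enlarged \cite{HM,HPP,MP}. We refer to the survey \cite{Dia} for the history of the problem.

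To our knowledge, no polynomial bound is known for the original local walk at any positive density in dimension $d\geq2$. There is a geometric reason for this. Discs can form configurations of arbitrarily low density in which none of them can make a small move \cite{Bor,Kah,HNL}. Near such a configuration the walk is arbitrarily slow, so one cannot hope for an estimate which is uniform in the starting point. Even a typical configuration contains spheres caged by their neighbours. Our purpose is to determine the rate of convergence in spite of these traps.

We turn to the precise setting. Let $\TT=\rr^d/L\mathbb Z^d$, let the spheres have diameter $1$, and put
\[
\Omega_n=\{x\in\TT^n;\ |x_i-x_j|>1\text{ for }i\neq j\},\qquad \rho=N/L^d .
\]
Let $\nu$ be the uniform probability on $\Omega_N$, and let $K_{h,i}$ be the operator $K_h$ acting on the $i$-th sphere. Each sphere attempts a move at rate one, so that a unit of time is one sweep. The semigroup $P_t=\exp\big(t\sum_i(K_{h,i}-1)\big)$ is self-adjoint on $L^2(\nu)$, with Dirichlet form $\mc E_h(f)=\sum_i\langle(1-K_{h,i})f,f\rangle$. Our main result reads as follows.

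\begin{theorem}\label{main}
Let $d\geq2$ and $A\geq1$. There are $\rho_0,c,C>0$, depending only on $d$ and $A$, with the following properties whenever $1\leq N\leq\rho_0L^d$ and $h\in]0,1]$.
\begin{enumerate}
\item[i)] There is a set $\mc B$ independent of $h$, with $\nu(\mc B)\leq L^{-A}$, such that
\[
\Var_\nu(f)\leq C\frac{L^2}{h^2}\,\mc E_h(f)+4N\int_{\mc B}f^2d\nu,\qquad f\in L^2(\nu).
\]
\item[ii)] For any probability $\mu\leq\Lambda\nu$ and any $t\geq0$,
\[
\|\mu P_t-\nu\|_{TV}\leq\sqrt\Lambda\,\big(e^{-cth^2/L^2}+L^{-A}\big).
\]
\item[iii)] If $h\geq L^{-A}$, then for all $x$ outside a set of $\nu$-measure at most $L^{-A}$,
\[
\|P_t(x,\cdot)-\nu\|_{TV}\leq L^{-A}\qquad\text{for }t\geq C\frac{L^2}{h^2}\log^2L .
\]
\item[iv)] Some probability $\mu\leq2\nu$ satisfies $\|\mu P_t-\nu\|_{TV}\geq\frac14e^{-Cth^2/L^2}$ for all $t$. If $t\leq cL^2/h^2$, then $\|P_t(x,\cdot)-\nu\|_{TV}\geq\frac12$ on a set of $\nu$-measure at least $\frac12$.
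\end{enumerate}
\end{theorem}

In our units, the assumption of \cite{DLM} is $N\leq cL$ in the plane. Theorem \ref{main} allows $N\leq\rho_0L^d$ in every dimension, and gives the dependence on all the parameters. It has two limitations. The density $\rho_0$ is small, and we do not try to reach the thresholds known for global moves. Moreover, iii) does not tell whether a prescribed starting point, such as a lattice, lies outside the exceptional set.

The proof has a parallel in the work of Christianson, Guillarmou and Michel \cite{CGM} on the ball walk on surfaces with cusps, where convergence is not uniform in the starting point either. They argue on the Dirichlet form and cut the surface into a compact core and ends. In an end they reduce the walk to a one-dimensional motion against an exponentially decaying weight, and they recombine the variances by averaging over a common region. We make a similar cut in the perforated torus $F$ seen by one sphere. The core is a network of wide channels. The ends are the cages, whose weight decays exponentially with their size. Unlike a cusp, a cage need not be attached to the core, and the other spheres must move to open it. Here too a single variable suffices: if the spheres of the cage are ordered by their distance to a point, the farthest one always has a cone of free directions, however tight the contacts are.

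Several other tools are classical. Inequalities of the form i) are weak Poincar\'e inequalities \cite{RoW}. We compare Dirichlet forms by paths \cite{DSC}, as is done for lattice gases with kinetic constraints \cite{BT}. The channels are those of Kesten \cite{Ke}; for random walks on percolation clusters see \cite{BM,MR}. The entropy estimate follows the recursive method of Lu and Yau \cite{LY}, and a related result for independent sets of given size in a graph is proved in \cite{JMPV}.

In Section 2 we rewrite the Dirichlet form and describe typical configurations. Section 3 contains an entropy estimate for global moves. In Section 4 we prove i), assuming an estimate on the ends which is established in Section 5. Section 6 gives the lower bounds iv), and the last section proves ii) and iii).

In Sections 2 to 5, constants depend only on $d$ unless otherwise stated, and $\rho$ is assumed smaller than such a constant. Since $L\geq\rho^{-1/d}$, making $\rho_0$ small also makes $L$ large.

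\section{Expressions of the Dirichlet form and geometry of configurations}

\subsection{Jumps and slides}
Let $V=L^d$, let $Z$ be the volume of $\Omega_N$, and let $v$ be the volume of the unit ball. We identify a sphere with its centre. For a configuration $\eta$ of at most $N$ spheres, $F(\eta)$ is the set of points at distance $>1$ from all of them. We assume $v\rho\leq1/4$, so that $|F(\eta)|\geq V/2$. Given a label $i$, we write $x=(p,\eta)$, where $p=x_i$ and $\eta\in\Omega_{N-1}$, and we set $f_{i,\eta}(p)=f(x)$. Then
\[
\mc E_h(f)=\frac1{2Zvh^d}\sum_i\int_{\Omega_{N-1}}\iint_{p,q\in F(\eta),\,|p-q|<h}\big(f_{i,\eta}(p)-f_{i,\eta}(q)\big)^2dp\,dq\,d\eta .
\]
Let $\Pi_if(x)$ be the mean of $f_{i,\eta}$ over $F(\eta)$. This is the conditional expectation given $\eta$.

Put $R=3\sqrt d$. For $U\subset\TT$ we define a form which counts rectilinear slides in $U$:
\[
\mc D_U(u)=\iint_{[p,q]\subset U,\ |p-q|\leq2R}(u(p)-u(q))^2dp\,dq,\qquad
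\mc D(f)=\frac1Z\sum_i\int_{\Omega_{N-1}}\mc D_{F(\eta)}(f_{i,\eta})\,d\eta .
\]
The next lemma, which uses a subdivision in the spirit of \cite{DLM}, accounts for the whole dependence on $h$.

\begin{lemma}\label{slide}
For $h\in]0,1]$ we have $\mc D(f)\leq Ch^{-2}\mc E_h(f)$.
\end{lemma}
\begin{proof}
Let $n=\lfloor2R/h\rfloor+1$ and $p_j=p+j(q-p)/n$. Then
\[
(u(p)-u(q))^2\leq n\sum_{j<n}(u(p_j)-u(p_{j+1}))^2 .
\]
The points $p_j$ lie on $[p,q]$ and satisfy $|p_j-p_{j+1}|<h$. The change of variables $(p,q)\mapsto(p_j,p_{j+1})$ has Jacobian $n^{-d}$. We obtain the factor $n^{d+2}h^d\leq Ch^{-2}$.
\end{proof}

\subsection{Sparse configurations}
Fix an integer $k$ with $k_0\leq k\leq L/100$, where $k_0=k_0(d)$ is large, and let $n_0$ be a multiple of $k$ in $[L/2,L]$. Divide $\TT$ into closed cubes of side $L/n_0\in[1,2]$, called \emph{cells}, and group these into cubes of $k^d$ cells, called \emph{boxes}. Each box is divided into \emph{rows} of $k$ cells parallel to the first axis. The \emph{window} $W_Q$ of a box $Q$ is the cube of $21^d$ boxes centred at $Q$. Its side is less than $L/2$, and we view it as a subset of $\rr^d$.

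We identify a set of cells with its union. It is \emph{face-connected} if its cells can be joined through common faces. The number of connected sets of $n$ cells containing a given cell is at most $C^n$. Given $\eta$, a cell is \emph{free} if it is contained in $F(\eta)$, and \emph{clear} if its distance to $\eta$ exceeds $4R$.

Let $b=b(d)$ bound the number of cells within distance $4R$ of a point, and put $\delta=\min(\frac1{2b},\frac1{32R})$. We say that a configuration is \emph{sparse} if, for every connected set $\Gamma$ of $n\geq k$ cells, at most $\delta n$ spheres lie within distance $4R$ of $\Gamma$. Deleting spheres preserves this property. Let $\mc B_k\subset\Omega_N$ be the set of configurations which are not sparse.

\begin{lemma}\label{peierls}
We have $\nu(\mc B_k)\leq L^d(C\rho^\delta)^k$.
\end{lemma}
\begin{proof}
Given the others, each sphere has density at most $2/V$. The $4R$-neighbourhood of $\Gamma$ has volume at most $Cn$. Hence it contains at least $m=\lceil\delta n\rceil$ spheres with probability at most
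\[
\binom Nm(2Cn/V)^m\leq(2eC\rho/\delta)^m\leq(2eC\rho/\delta)^{\delta n}.
\]
It remains to sum over $\Gamma$ and over $n\geq k$.
\end{proof}

A \emph{cluster} of a configuration $\zeta$ is a connected component of $\bigcup_j\overline B(\zeta_j,R)$. The \emph{cage} $S=S(\Sigma,\eta)$ of a row $\Sigma$ is the set of spheres of $\eta$ which can be reached from $\Sigma$ by a chain of spheres with steps of length at most $4R$. Thus all other spheres are at distance $>4R$ from $\Sigma\cup S$.

\begin{lemma}\label{cage}
Let $\eta$ be sparse. Then $S$ has at most $2\delta k$ spheres, all within distance $k/4$ of $\Sigma$, and $\Sigma\cup S$ is contained in a connected set of at most $2k$ cells. For $p\in\Sigma$, the clusters of any subset of $\eta\cup\{p\}$ have diameter at most $k/4$.
\end{lemma}
\begin{proof}
Add to $\Sigma$ the cells within distance $4R$ of $S$. This gives a connected set of at most $k+b|S|$ cells, so $|S|\leq\delta(k+b|S|)$. Hence $|S|\leq2\delta k$, and the first assertions follow. The centres of a cluster lie either in $S\cup\{p\}$ or in the cage of another row. Its diameter is therefore at most $2R(2\delta k+1)\leq k/4$.
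\end{proof}

\subsection{Connected sets of free cells}
A point is \emph{exterior} for $\zeta$ if, for each cluster of $\zeta$, it lies on a path of diameter at least $k$ which avoids that cluster. The path may depend on the cluster.

\begin{lemma}\label{topo}
Suppose that the clusters of $\zeta$ have diameter at most $k/4$. Let $p,q$ be exterior points of a window $W$, at distance at least $k$ from $\partial W$. Then $p$ and $q$ lie in the same face-connected component of the set of free cells of $W$.
\end{lemma}
\begin{proof}
No single cluster separates $p$ from $q$ in the interior $W^\circ$. This is obvious if the cluster misses $[p,q]$. Otherwise it is contained in a closed ball of radius $k/4$ inside $W^\circ$. Both points can be joined to the complement of this ball while avoiding the cluster, and the complement is connected because $d\geq2$.

If two disjoint relatively closed subsets of $W^\circ$ do not separate $p$ from $q$, then neither does their union. This is the Phragm\'en--Brouwer property, which follows from the Mayer--Vietoris sequence and $H_1(W^\circ)=0$. By induction, some path in $W^\circ$ joins $p$ to $q$ and avoids all clusters. The cells that it meets form a face-connected set. They are free, since $R-2\sqrt d\geq1$.
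\end{proof}

We write $u_Y$ for the mean of $u$ over $Y$.

\begin{lemma}\label{cells}
If $Y$ is a face-connected set of $n$ cells, then $\int_Y(u-u_Y)^2\leq Cn^2\mc D_Y(u)$.
\end{lemma}
\begin{proof}
The union of two cells $a,a'$ with a common face is convex and has diameter at most $2R$. Thus $\int_a(u-u_a)^2\leq\mc D_a(u)$ and $(u_a-u_{a'})^2\leq\mc D_{a\cup a'}(u)$. Joining any two cells of $Y$ by a chain of at most $n$ cells, we get $(u_a-u_{a'})^2\leq Cn\mc D_Y(u)$ for all $a,a'\subset Y$. The result follows by summing over $a$.
\end{proof}

\section{Entropy estimate for global moves}

For $g\geq0$ we put $\Ent_\nu(g)=\int g\log(g/\nu(g))\,d\nu$, and we denote relative entropy by $H(\cdot|\cdot)$.

\begin{proposition}\label{tensor}
For bounded $g\geq0$ and for $f\in L^2(\nu)$,
\[
\Ent_\nu(g)\leq4\sum_i\int g\log\frac g{\Pi_ig}\,d\nu,\qquad \Var_\nu(f)\leq4\sum_i\|f-\Pi_if\|^2_{L^2(\nu)} .
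\]
\end{proposition}
\begin{proof}
The second inequality follows from the first by taking $g=1+\epsilon f$ with $f$ bounded and letting $\epsilon\to0$. We prove the first one by induction on $n$, for all uniform laws $\sigma$ on $\Omega_n\cap F(\xi)^n$, where $\xi$ consists of at most $N-n$ fixed spheres. The case $n=1$ is trivial.

Let $n\geq2$ and let $\mu=g\sigma$ be a probability. Put $H=H(\mu|\sigma)$, $\mu'=(\Pi_ig)\sigma$ and $T_i=H(\mu|\mu')$. We must show that $H\leq4\sum_iT_i$. A subscript $i$ on a measure denotes its $i$-th marginal. The chain rule and the induction hypothesis, applied conditionally on $x_i$, give
\begin{equation}\label{chain}
H\leq H(\mu_i|\sigma_i)+4\sum_{j\neq i}T_j .
\end{equation}
Let $\phi=d\mu_i'/d\sigma_i$ and $\chi=\int(\phi-1)^2d\sigma_i$. We have $H(\mu_i|\mu_i')\leq T_i$, and the variational formula for entropy gives $\int\log\phi\,d\mu_i\leq H(\mu_i|\mu_i')+\log\int\phi\,d\mu_i'$. Since $\int\phi\,d\mu_i'=1+\chi$, it follows that
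\begin{equation}\label{marg}
H(\mu_i|\sigma_i)\leq2T_i+\chi .
\end{equation}

We claim that $\chi\leq CH/V$. Let $\eta$ denote the $n-1$ other moving spheres. For a bounded function $a$ on $\TT$, let $G(\eta)$ be the mean of $a$ over $F(\xi,\eta)$, so that
\[
\int a\,d(\mu_i'-\sigma_i)=\mu(G)-\sigma(G).
\]
Put $\beta(p)=\int_{B(p,1)}|a|$. Moving one sphere of $\eta$ from $p$ to $q$ changes $G$ by at most $CV^{-1}(\beta(p)+\beta(q)+V^{-1}\|a\|_1)$. The balls $B(\eta_j,1)$ have bounded overlap, so $\sum_j\beta(\eta_j)^2\leq C\|a\|_2^2$. Also $\|\beta\|_2\leq v\|a\|_2$ and $\|a\|_1^2\leq V\|a\|_2^2$. Let $G_j'$ be the value of $G$ after the $j$-th sphere of $\eta$ has been resampled uniformly among the positions allowed by $\xi$ and the rest of $\eta$. Using $n\leq V$, we find that for every $\eta$,
\[
\sum_j\mathbb E\big[(G-G_j')^2\,\big|\,\eta\big]\leq CV^{-2}\|a\|_2^2 .
\]
Let $\sigma'$ be the uniform law on $\Omega_{n-1}\cap F(\xi)^{n-1}$. Recall that $\Ent(e^X)\leq\mathbb E[e^X(X-X')^2]$ when $X'$ is an independent copy of $X$. The induction hypothesis for $\sigma'$ therefore yields
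\[
\Ent_{\sigma'}(e^{\lambda G})\leq C\lambda^2V^{-2}\|a\|_2^2\,\sigma'(e^{\lambda G}),\qquad\lambda\in\rr .
\]
The law of $\eta$ under $\sigma$ has a density with respect to $\sigma'$ which is proportional to $|F(\xi,\eta)|$, and so lies between $1/2$ and $2$. Since $\Ent(g)=\inf_{s>0}\int(g\log(g/s)-g+s)$ with a non-negative integrand, the same inequality holds for $\sigma$, with $4C$ in place of $C$. Integrating it in $\lambda$ (the Herbst argument \cite{Le}) gives $\log\sigma(e^{\lambda(G-\sigma(G))})\leq C\lambda^2V^{-2}\|a\|_2^2$. By the variational formula,
\[
\mu(G)-\sigma(G)\leq CV^{-1}\|a\|_2\sqrt H .
\]
Thus the Lebesgue densities satisfy $\|\mu_i'-\sigma_i\|_2^2\leq CH/V^2$. A point of $F(\xi)$ belongs to $F(\xi,\eta)$ with probability at least $1-2v\rho\geq1/2$. Hence $\sigma_i\geq1/(2V)$ on $F(\xi)$, and the claim follows.

Summing \eqref{chain} and \eqref{marg} over $i$, we get $(n-C\rho)H\leq(4n-2)\sum_iT_i$. This closes the induction when $C\rho\leq1/2$.
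\end{proof}

\section{Poincar\'e inequality of order $h^2/L^2$}

In this section we compare global moves with local ones.

\begin{theorem}\label{compare}
There is $C_1=C_1(d)>1$ such that for $k_0\leq k\leq L/100$, $h\in]0,1]$ and $f\in L^2(\nu)$,
\[
\sum_i\|f-\Pi_if\|^2_{L^2(\nu)}\leq C\,\frac{L^2+C_1^k}{h^2}\,\mc E_h(f)+N\int_{\mc B_k}f^2d\nu .
\]
\end{theorem}

Here is the outline. Once the other spheres are frozen, the left side is a sum of variances over $F(\eta)$. We compare the value at each point with a mean over a nearby piece of the core, and then compare these means with one another. The first step costs $C_1^k$ and the second costs $L^2$. These costs add rather than multiply, which is why the final constant is sharp.

Let $\eta$ be sparse. The \emph{core} $M_Q=M_Q(\eta)$ of a box $Q$ is the union of the cells of $Q$ which belong to a face-connected set of clear cells of diameter at least $k$. Its points are exterior for $\eta$. We put $\bar u_Q=u_{M_Q}$.

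\begin{lemma}\label{core}
If $\eta$ is sparse, then $|M_Q|\geq k^d/4$ for every box $Q$, and for $u\in L^2(F(\eta))$,
\[
k^d\inf_{s\in\rr}\sum_Q(\bar u_Q-s)^2\leq C(L^2+k^{2d})\,\mc D_{F(\eta)}(u).
\]
\end{lemma}
\begin{proof}
Consider a line $\mc T$ of $n_0/k$ boxes parallel to one of the axes. Cut it open along a face of a box, and slice it into $k^{d-2}$ planar strips of $n_0\times k$ cells. A connected set of $n$ cells crossing a strip in the short direction has $n\geq k$. At most $b\delta n\leq n/2$ of its cells fail to be clear, so at least $k/2$ are clear. By planar duality, one must therefore remove at least $k/2$ clear cells to destroy all face-connected clear crossings in the long direction. Menger's theorem provides at least $k/2$ disjoint crossings of this kind, and fewer than $k/4$ of them can have more than $4n_0$ cells.

Thus $\mc T$ contains at least $k^{d-1}/4$ disjoint clear channels $\gamma$, each of at most $4n_0$ cells. Each channel has at least $k$ cells in every box $Q$ of $\mc T$, and these cells belong to $M_Q$. This proves $|M_Q|\geq k^d/4$.

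By Lemmas \ref{cage} and \ref{topo}, $M_Q$ lies in one face-connected set of free cells of $W_Q$. Lemma \ref{cells} then gives
\[
\int_{M_Q}(u-\bar u_Q)^2\leq Ck^{2d}\mc D_{F(\eta)\cap W_Q}(u),\qquad
\int_\gamma(u-u_\gamma)^2\leq CL^2\mc D_\gamma(u).
\]
Averaging over the common region $\gamma\cap Q$, we have
\[
k(\bar u_Q-u_\gamma)^2\leq2\int_{\gamma\cap Q}(u-\bar u_Q)^2+2\int_{\gamma\cap Q}(u-u_\gamma)^2 .
\]
We sum over the channels and the boxes of $\mc T$, and obtain
\[
k^d\inf_s\sum_{Q\subset\mc T}(\bar u_Q-s)^2\leq Ck^{2d}\sum_{Q\subset\mc T}\mc D_{F(\eta)\cap W_Q}(u)+CL^2\mc D_{F(\eta)\cap\mc T}(u).
\]
The boxes form a product grid, so the variance over all boxes is at most the sum over the $d$ directions of the mean variances along lines (the Efron--Stein inequality). Since the windows have bounded overlap, summing over $\mc T$ ends the proof.
\end{proof}

For a row $\Sigma$ of a box $Q$, let $Q'$ be the translate of $Q$ by three boxes along the first axis, and set
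\[
I_\Sigma(f)=\frac1Z\sum_i\int_{\eta\text{ sparse}}\int_{\Sigma\cap F(\eta)}\frac1{|M_{Q'}|}\int_{M_{Q'}}\big(f_{i,\eta}(p_0)-f_{i,\eta}(q_0)\big)^2dq_0\,dp_0\,d\eta .
\]
The estimate on the ends is the following, and Section 5 is devoted to it.

\begin{proposition}\label{ends}
We have $\sum_\Sigma I_\Sigma(f)\leq C^k\mc D(f)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{compare}]
The left side equals
\[
\frac1Z\sum_i\int_{\Omega_{N-1}}\inf_s\int_{F(\eta)}(f_{i,\eta}-s)^2\,d\eta .
\]
If $\eta$ is not sparse we take $s=0$. Then $(p,\eta)\in\mc B_k$ for all $p\in F(\eta)$, so these terms contribute at most $N\int_{\mc B_k}f^2d\nu$. If $\eta$ is sparse and $u=f_{i,\eta}$, we write
\[
\inf_s\int_{F(\eta)}(u-s)^2\leq2\sum_Q\int_{F(\eta)\cap Q}(u-\bar u_{Q'})^2+2(2k)^d\inf_s\sum_Q(\bar u_Q-s)^2 .
\]
By Jensen's inequality, the first term contributes at most $2\sum_\Sigma I_\Sigma(f)$. We conclude by Proposition \ref{ends} and Lemmas \ref{core} and \ref{slide}.
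\end{proof}

\begin{proof}[Proof of Theorem \ref{main} i)]
Take $k=\lfloor2\log L/\log C_1\rfloor$, which is admissible for large $L$, and $\mc B=\mc B_k$. Then $C_1^k\leq L^2$. By Lemma \ref{peierls}, $\nu(\mc B)\leq L^{-A}$ once $\rho\leq\rho_0(d,A)$. Theorem \ref{compare} becomes
\begin{equation}\label{key}
\sum_i\|f-\Pi_if\|^2_{L^2(\nu)}\leq C\frac{L^2}{h^2}\mc E_h(f)+N\int_{\mc B}f^2d\nu,
\end{equation}
and it remains to apply Proposition \ref{tensor}.
\end{proof}

\section{Escape from the ends}

We fix a row $\Sigma$ of a box $Q$. We write $W=W_Q$, and we denote by $z$ the centre of $Q'$. The distance between $Q$ and $Q'$ is at least $2k$.

\subsection{Moving one sphere}
Let $\kappa=\kappa(d)>0$ be a small constant, to be fixed in Lemma \ref{legal}. A pair $(p,q)\in W\times W$ is \emph{linked} for $\zeta\in\Omega_{N-1}$ if $q$ lies in a face-connected component $Y$ of the free cells of $W$ such that
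\begin{equation}\label{link}
\big|\{p'\in Y;\ |p-p'|\leq2R,\ [p,p']\subset F(\zeta)\}\big|\geq\kappa k^{1-d}.
\end{equation}

\begin{lemma}\label{linked}
We have $\iint_{(p,q)\text{ linked}}(u(p)-u(q))^2dp\,dq\leq Ck^{5d}\,\mc D_{F(\zeta)\cap W}(u)$.
\end{lemma}
\begin{proof}
We average the inequality $(u(p)-u(q))^2\leq2(u(p)-u(p'))^2+2(u(p')-u(q))^2$ over the set in \eqref{link}, and integrate in $(p,q)$. The left side of the statement is then at most
\[
\frac{2k^{d-1}}\kappa\,|W|\Big(\mc D_{F(\zeta)\cap W}(u)+\sum_Y\iint_{Y\times Y}(u(p')-u(q))^2dp'dq\Big).
\]
By Lemma \ref{cells}, each double integral is at most $Ck^{3d}\mc D_Y(u)$.
\end{proof}

\subsection{Taking a cage apart}
Fix a label $i$, a sparse $\eta$, and points $p_0\in\Sigma\cap F(\eta)$ and $q_0\in M_{Q'}$. Let $S$ be the cage of $\Sigma$ in $\eta$, and let $m=|S|\leq k$. We give each sphere $j$ of $S$ a \emph{target} $w_j\in M_{Q'}$, in such a way that $q_0$ and the $w_j$ are at mutual distances $>2R$. The target of the sphere $i$ is $q_0$. By Lemma \ref{core}, the set of admissible $w=(w_j)$ has volume at least
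\begin{equation}\label{store}
(k^d/4-Ck)^m\geq(k^d/8)^m .
\end{equation}
We consider two sequences of moves, with ties broken by the labels.
\begin{enumerate}
\item[(1)] Starting from $(p_0,\eta)$, send the spheres of $S\cup\{i\}$ to their targets one at a time, in decreasing order of their distance to $z$.
\item[(2)] Starting from $(q_0,\eta)$, do the same with the spheres of $S$.
\end{enumerate}
Both sequences end at the same configuration. Together they join $(p_0,\eta)$ to $(q_0,\eta)$ in $2m+1$ moves.

\begin{lemma}\label{legal}
Suppose that one of these moves takes a sphere from $p$ to $q$, the other spheres being at $\zeta$. Then $(p,q)$ is linked for $\zeta$.
\end{lemma}
\begin{proof}
The spheres of $\zeta$ are of three kinds:
\begin{itemize}
\item \emph{waiting} spheres, which belong to $S\cup\{i\}$ and are not yet at their targets;
\item \emph{stored} spheres, which are at their targets;
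\item \emph{fixed} spheres, which are all the others.
\end{itemize}
Stored and fixed spheres are at distance $>4R$ from $\Sigma\cup S$, where $S$ refers to the original positions. Each stored sphere forms a cluster by itself. So no cluster mixes two kinds, and by Lemma \ref{cage} all clusters have diameter at most $k/4$.

The target $q$ is exterior for $\zeta$. A cluster of fixed spheres is avoided by a path of clear cells, because $q\in M_{Q'}$. A cluster of waiting spheres lies within distance $k/4+R$ of $Q$, and a stored sphere is at distance $>2R$ from $q$. Each of these clusters is avoided by a segment of length $k$ issued from $q$.

Let now $y$ be a waiting sphere. Since $|y-z|\leq|p-z|$, we have $\langle p-y,p-z\rangle\geq\frac12|p-y|^2$. As $|p-y|>1$, it follows that
\[
\langle p-y,p-z'\rangle\geq\tfrac12|p-y|\,(|p-y|-1)\geq0\qquad\text{for all }z'\in B(z,\tfrac12).
\]
Hence, for $\omega=(p-z')/|p-z'|$ and $s\geq0$,
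\begin{equation}\label{cone}
|p+s\omega-y|^2\geq|p-y|^2+s^2 .
\end{equation}
Since $k\leq|p-z|\leq Ck$, the points $p'=p+s\omega$ with $z'\in B(z,\frac12)$ and $R<s<2R$ fill a set of volume at least $\kappa k^{1-d}$, for a suitable $\kappa(d)$.

Take such a point $p'$. The segment $[p,p']$ stays at distance $>1$ from the waiting spheres by \eqref{cone}, and at distance $>2R$ from the others. So $[p,p']\subset F(\zeta)$. Moreover $p'$ is exterior. Indeed, by \eqref{cone}, the segment of length $k$ issued from $p'$ in the direction $\omega$ avoids the clusters of waiting spheres. The other clusters are disjoint from the open $3R$-neighbourhood of $\Sigma\cup S$, which is connected, contains $p'$, and has diameter at least $k$. By Lemma \ref{topo}, all the points $p'$ lie in the same component $Y$ as $q$.
\end{proof}

\subsection{Proof of Proposition \ref{ends}}
By the Cauchy--Schwarz inequality, $(f_{i,\eta}(p_0)-f_{i,\eta}(q_0))^2$ is at most $2m+1$ times the sum of the squared increments of $f$ along the moves. We average over the admissible $w$. By \eqref{store} and Lemma \ref{core}, the two normalizing factors, for $q_0$ and for $w$, have product at most $(8k^{-d})^m$.

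Consider a move in which the sphere $j$ goes from $p$ to $q$, with the others at $\zeta$. Let $J'$ be the set of stored labels and $J''$ the set of waiting labels. Put $r=|J'|$, so that $|J''|=m-r$. Once these sets, the labels $i,j$ and the sequence (1) or (2) are fixed, the variables $(\eta,p_0,q_0,w)$ are a permutation of the following ones:
\begin{itemize}
\item the variables $(\zeta,p,q)$;
\item the $r$ original positions of the stored spheres (for the sphere $i$ this is $p_0$);
\item the $m-r$ targets of the waiting spheres.
\end{itemize}
In particular the change of variables has Jacobian one.

We fix $(j,\zeta,p,q)$, $m$ and $r$, and bound the sum and integral over the remaining data. By Lemma \ref{cage}, the original positions of the spheres of $S\cup\{i\}$ lie in a connected set $\Gamma\supset\Sigma$ of at most $2k$ cells. There are at most $C^k$ choices for $\Gamma$. Each cell contains a bounded number of spheres, so, given $\Gamma$:
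\begin{itemize}
\item $J'$ consists of spheres of $\zeta$ in $Q'$, which leaves at most $(Ck^d)^r/r!$ choices;
\item their original positions range over a volume at most $(Ck)^r$;
\item $J''$ consists of spheres of $\zeta$ in $\Gamma$, which leaves at most $2^{Ck}$ choices;
\item their targets range over a volume at most $(Ck^d)^{m-r}$.
\end{itemize}
There remain $m+1$ choices for $i$ and two for the sequence. The total weight of the move $(j,\zeta,p,q)$ is thus at most
\[
C^k2^{Ck}\sum_{0\leq r\leq m\leq k}2(2m+1)(m+1)\,(8k^{-d})^m(Ck^d)^m\frac{(Ck)^r}{r!}\leq C_2^k,
\]
because the powers of $k^d$ cancel and $\sum_r(Ck)^r/r!\leq e^{Ck}$. Lemmas \ref{legal} and \ref{linked} now give
\[
I_\Sigma(f)\leq\frac{Ck^{5d}C_2^k}Z\sum_j\int_{\Omega_{N-1}}\mc D_{F(\zeta)\cap W_Q}(f_{j,\zeta})\,d\zeta .
\]
Each box has $k^{d-1}$ rows and the windows have bounded overlap, so the proposition follows by summing over $\Sigma$.\qed

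\section{Upper bound on the rate of convergence}

We prove Theorem \ref{main} iv). Let $X_t$ be the walk, and let $\phi(x)=\exp(2\pi\mathrm i\,x_1\cdot e_1/L)$, where $e_1$ is the first basis vector. By translation invariance, $\phi$ is uniform on the unit circle under $\nu$.

For $f=\operatorname{Re}\phi$ we have $\nu(f)=0$, $\nu(f^2)=\frac12$ and $\mc E_h(f)\leq2\pi^2h^2/L^2$. Take $\mu=(1+f)\nu$. The spectral theorem and Jensen's inequality give
\[
2\|\mu P_t-\nu\|_{TV}\geq\langle P_tf,f\rangle\geq\tfrac12e^{-4\pi^2th^2/L^2}.
\]

Next, $\mathbb E_\nu|\phi(X_t)-\phi(X_0)|^2\leq2t\,\mc E_h(\phi)\leq4\pi^2th^2/L^2$. Suppose that the right side is at most $1/32$. Then $\mathbb E_x|\phi(X_t)-\phi(x)|^2\leq1/16$ on a set of measure at least $1/2$. For such $x$, the set $\{|\phi-\phi(x)|\leq1/2\}$ has probability at least $3/4$ under $P_t(x,\cdot)$, and less than $1/4$ under $\nu$.\qed

\section{Total variation estimates}

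From now on constants may depend on $A$, and we put $\tau=L^2/h^2$.

\subsection{Initial laws with bounded density}
We prove ii). Apply i) with the exponent $2A+d+1$, so that $4N\nu(\mc B)\leq L^{-2A}$. For $0\leq f\leq1$, the function $w(t)=\Var_\nu(P_tf)$ satisfies
\[
w'=-2\mc E_h(P_tf)\leq-\frac{2c}\tau\,(w-L^{-2A}).
\]
Hence $w(t)\leq e^{-2ct/\tau}+L^{-2A}$. If $\mu\leq\Lambda\nu$, then $|\mu(P_tf)-\nu(f)|\leq\sqrt{\Lambda w(t)}$ by the Cauchy--Schwarz inequality, and ii) follows.\qed

\subsection{Deterministic initial configurations}
We prove iii). Put $B=10(A+d)$, and take $\rho_0$ so small that $\nu(\mc B)\leq L^{-B}$ in \eqref{key} and that ii) holds with the exponent $B$.

The law $P_t(x,\cdot)$ has a singular part, hence infinite entropy. We therefore begin with a regularized walk. Partition $\TT$ into $J$ congruent cubes of diameter $\theta\in[L^{-B}/2,L^{-B}]$, called \emph{pixels}. Then $L^B\leq J\leq L^C$. Let $\Pi_i'$ be the conditional expectation given the other spheres and the pixel of $x_i$. The regularized walk $X'$ has generator
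\[
\sum_i(K_{h,i}-1)+\sum_i(\Pi_i'-1),
\]
and it is reversible for $\nu$. For $x\in\Omega_N$, we start it from $\nu$ conditioned on every sphere being in the same pixel as in $x$. Let $g_t^x$ be the density of its law at time $t$. As $x$ varies this density ranges over a finite family, and
\begin{equation}\label{mean}
\int g_t^x\,d\nu(x)=1 .
\end{equation}

\begin{lemma}\label{entropy}
Let $e(t)=\int\Ent_\nu(g_t^x)\,d\nu(x)$. Then $e(t)\leq L^{d+1-B}$ for $t\geq C\tau\log^2L$.
\end{lemma}
\begin{proof}
We have $e(0)\leq N\log J$. Replacing $g_0^x$ by $(1-\epsilon)g_0^x+\epsilon$ and letting $\epsilon\to0$ at the end, we may assume that $g=g_t^x$ is bounded below. Using $(a-a')\log(a/a')\geq4(\sqrt a-\sqrt{a'})^2$ for the Metropolis moves and Jensen's inequality for the others, we get
\begin{equation}\label{diss}
-\frac d{dt}\Ent_\nu(g)\geq4\mc E_h(\sqrt g)+\sum_i\int g\log\frac g{\Pi_i'g}\,d\nu .
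\end{equation}
On the other hand,
\begin{equation}\label{split}
\int g\log\frac g{\Pi_ig}\,d\nu=\int g\log\frac g{\Pi_i'g}\,d\nu+\int\Pi_i'g\,\log\frac{\Pi_i'g}{\Pi_ig}\,d\nu .
\end{equation}

Let $\alpha_i$ be the conditional probability, given the other spheres, of the pixel occupied by the $i$-th sphere. Then $\Pi_i'g\leq\Pi_ig/\alpha_i$. Since $s\log s-s+1\leq C(1+\log_+s)(\sqrt s-1)^2$ for $s\geq0$, the last term of \eqref{split} is at most
\[
C\int\log(e/\alpha_i)\big(\sqrt{\Pi_i'g}-\sqrt{\Pi_ig}\big)^2d\nu .
\]
By the convexity of $s\mapsto(\sqrt s-a)^2$ for $a\geq0$,
\[
\big\|\sqrt{\Pi_i'g}-\sqrt{\Pi_ig}\big\|^2\leq\big\|\sqrt g-\sqrt{\Pi_ig}\big\|^2\leq2\big\|\sqrt g-\Pi_i\sqrt g\big\|^2 .
\]
Put $\psi_i=\log(e/\alpha_i)\mathbf 1_{\alpha_i<J^{-3}}$. The last term of \eqref{split} is therefore at most
\[
C\log J\,\big\|\sqrt g-\Pi_i\sqrt g\big\|^2+C\int\psi_i\,(\Pi_i'g+\Pi_ig)\,d\nu .
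\]
There are only $J$ pixels, so $\int\psi_i\,d\nu\leq J^{-2}\log(eJ^3)\leq C/J$.

We now combine Proposition \ref{tensor}, the inequality \eqref{key} for $f=\sqrt g$, and \eqref{diss}, and we integrate in $x$. The two error terms, $N\int_{\mc B}g\,d\nu$ and the one involving $\psi_i$, are linear in $g$. By \eqref{mean}, they may be evaluated at $g=1$. This gives
\[
e(t)\leq-C\tau\log J\;e'(t)+CN\nu(\mc B)\log J+CN/J .
\]
Thus $e(t)\leq N\log J\,e^{-t/(C\tau\log J)}+CL^{d-B}\log L$, which proves the lemma.
\end{proof}

Fix $t_1=C\tau\log^2L$ with $C$ large.

\begin{lemma}\label{moved}
Under $\mathbb P_\nu$, the probability that some sphere of $X$ makes no move during a given time interval of length $t_1$ is at most $CL^{d-B/2}$.
\end{lemma}
\begin{proof}
Divide $\TT$ into $n=\lceil L^{B/2}\rceil$ equal slabs. The law $\nu$ conditioned on the $i$-th sphere lying in a given slab is at most $n\nu$. By ii), this sphere lies in the same slab after time $t_1$ with probability at most $1/n+2\sqrt nL^{-B}\leq CL^{-B/2}$. We average over the slabs and sum over $i$.
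\end{proof}

It remains to couple the two walks. We run $X$ from $x$. We run $X'$ as above until time $t_1$, and with Metropolis moves only from $t_1$ to $2t_1$. Both walks use the same clocks for the Metropolis moves, and at each attempt the two proposed positions are maximally coupled. We say that the coupling fails if the proposals differ, or if exactly one of them is accepted.

Until the first failure, each sphere lies in the same pixel in both walks. The proposals then differ with probability at most $C\theta/h$. A common proposal $q$ for the sphere $i$ can be accepted in only one walk only if $\big||q-X_j|-1\big|\leq\theta$ for some $j\neq i$. Boundedly many spheres $j$ are close enough for this to occur, and $\theta\leq h\leq1$, so this event also has probability at most $C\theta/h$. Since $h\geq L^{-A}$, the probability of a failure before time $2t_1$ is at most
\[
CNt_1\theta/h\leq CL^{d+2+3A-B}\log^2L .
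\]

If there is no failure and every sphere moves between $t_1$ and $2t_1$, then $X_{2t_1}=X'_{2t_1}$. By Pinsker's inequality and Lemmas \ref{entropy} and \ref{moved},
\[
\int\|P_{2t_1}(x,\cdot)-\nu\|_{TV}\,d\nu(x)\leq L^{(d+1-B)/2}+CL^{d+2+3A-B}\log^2L+CL^{d-B/2}.
\]
For large $L$ the right side is at most $L^{-2A}$. Markov's inequality gives iii) at time $2t_1$, and the distance to $\nu$ is non-increasing in $t$. This completes the proof of Theorem \ref{main}.\qed

\end{document}
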